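\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\St}{S^{\rm tan}}
\newcommand{\Sr}{S^{\rm rad}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}

\title[The pressure at a Navier-Stokes singularity]{The pressure tends to minus infinity at a Navier-Stokes singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every neighborhood of a singular point of the 3D Navier-Stokes equations, the scale invariant $L^{3/2,1}$ norm of the negative part of the pressure tends to infinity at the singular time. Equivalently, a one-sided critical bound of any size, on a single sequence of times, implies regularity. In particular the minimum of the pressure tends to $-\infty$. We also prove that the maximum of the head pressure tends to $+\infty$, and we give a regularity criterion in terms of the Newtonian potential of the negative part of the pressure at one point. The results are local, allow a force, and use no assumption on the rate of blow up.
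\end{abstract}

\maketitle

\section{Introduction}
We show that the pressure of a viscous incompressible fluid is very negative at all times close to a singularity. Let $u$ be a smooth finite energy solution of
\begin{equation}\label{ns}
\pa_tu+u\cdot\na u-\Delta u+\na p=f,\qquad \na\cdot u=0
\end{equation}
in $\R^3\times[0,T)$, which is unbounded in every neighborhood of $(x_0,T)$. We write $p_\pm=\max(\pm p,0)$. Our main result is that
\begin{equation}\label{main}
\lim_{t\uparrow T}\|p_-(\cdot,t)\|_{L^{3/2,1}(B_\rho(x_0))}=\infty
\qquad\text{for every }\rho>0.
\end{equation}
The Lorentz norm in (\ref{main}) is invariant under the scaling of the equations. We prove also that, with an absolute constant $\epsilon_0>0$,
\begin{equation}\label{point}
\liminf_{t\uparrow T}\int_{B_\rho(x_0)}\frac{p_-(y,t)}{|y-x_0|}\,dy\ge\epsilon_0
\qquad\text{for every }\rho>0,
\end{equation}
and that
\begin{equation}\label{minmax}
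\lim_{t\uparrow T}\ \inf_{B_\rho(x_0)}p=-\infty,\qquad
\lim_{t\uparrow T}\ \sup_{B_\rho(x_0)}\Big(p+\frac{|u|^2}2\Big)=+\infty .
\end{equation}
These statements follow from local criteria for suitable weak solutions. We include a force because singularities do occur with smooth forces; see (\cite{leiren}) for a proof of this result of OpenAI.

For the velocity, the passage from an upper limit to a limit is well understood. The $L^3$ norm is unbounded at a singularity (\cite{ess}). Seregin proved that it tends to infinity (\cite{seregin}), and this was extended to Besov norms and localized in (\cite{abbesov}), (\cite{ablocal}). Less is known about the pressure. The scale invariant criteria of (\cite{bg}) involve both signs of $p$, and they require smallness at the endpoint $L^\infty(dt;L^{3/2})$; see (\cite{bw}) for a discussion of the endpoint cases. The work closest to ours is that of Seregin and \v Sver\'ak (\cite{ss}). They prove regularity for the Cauchy problem if $p\ge -g$ or $|u|^2+2p\le g$ at all times, where the potentials $\int_{B_R(x)}g(y,t)|y-x|^{-1}dy$ of $g\ge0$ are bounded uniformly in $x$ and $t$, and are continuous from the left in $t$. This gives (\ref{minmax}) along some sequence of times. Theorems \ref{tpoint} and \ref{thead} below need these potentials only at one point and on one sequence of times. Theorem \ref{tmain}, which gives (\ref{main}), allows the potential to concentrate, which the continuity assumption forbids. We do not know of an earlier published criterion in which a bound on the pressure is imposed only on a sequence of times.

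Our starting point is the monotonicity equation of Constantin (\cite{constantin}) for the spherical average
\[
b(r)=\frac1{4\pi r^2}\int_{|y|=r}\Big(p+\Big(\frac{y}{|y|}\cdot u\Big)^2\Big)dS .
\]
It shows that $r^2b(r)$ increases, up to an error which is the potential of $p_-$. An equivalent identity is the basis of (\cite{ss}), from where we take also the observation that it forces rescaled velocities to become radial. At a time when the potential is bounded, the energy in a ball is bounded by a multiple of the radius. We rescale from such times, as in (\cite{seregin}), and obtain a limit solution which vanishes at the final time.

The difficulty is that this limit need not decay at spatial infinity, and decay is what permits the use of backward uniqueness in (\cite{ess}), (\cite{seregin}). The pressure does not see straight jets. For instance, $u=\delta^{-1}a(y_1/\delta,y_2/\delta)e_3$, with $0\ne a\in C_0^\infty(\R^2)$, has zero pressure and bounded energy in the unit ball, while its $L^{3,\infty}$ norm there is of order $\delta^{-1/3}$. The new ingredient is a version of the monotonicity formula on long ellipsoids. It shows that straight jets are all that the rescaled initial energy can contain at infinity. A jet leaves a half-space almost empty. We can then use backward uniqueness twice, first to remove the jets and then to remove the singularity.

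The proofs give no rate in (\ref{main}). We do not know whether (\ref{main}) holds with $L^{3/2}$ in place of $L^{3/2,1}$, or whether the left side of (\ref{point}) is always infinite.

Section 2 contains the calculations at fixed time. In section 3 we propagate a weighted energy bound from one time, and in section 4 we study the rescaled limits. The local criteria are proved in section 5, and (\ref{main})--(\ref{minmax}) are deduced in section 6. The known regularity and uniqueness results that we use are stated in the Appendix.

\section{Averages over balls and ellipsoids}
We denote by $B_r(x)$ the open ball, and we put $B_r=B_r(0)$, $\xi=y/|y|$. Repeated indices are summed. We have to take weak limits in the equation $-\Delta p=\pa_i\pa_j(u_iu_j)$, so we work with measures. Let $S$ be a Radon measure on an open set $\Omega\subset\R^3$, with values in the nonnegative symmetric matrices, and let $P$ be a signed Radon measure, with
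\begin{equation}\label{peq}
\pa_i\pa_jS_{ij}+\Delta P=0\quad\text{in }\Omega .
\end{equation}
The basic example is $S=u\otimes u\,dy$, $P=p\,dy$. We put $\mu={\rm tr}\,S$ and, away from the origin, $\Sr=S_{ij}\xi_i\xi_j$, $\St=\mu-\Sr$. Let
\begin{equation}\label{m}
m(r)=\frac1r(\mu+3P)(B_r).
\end{equation}

\begin{lemma}\label{lmono}
If $0<r<R$ and $\overline{B_R}\subset\Omega$, then
\begin{equation}\label{mono}
m(R)-m(r)=\int_{r\le|y|<R}\frac{d\St+2\,dP}{|y|}.
\end{equation}
\end{lemma}
\pf Let $\varphi_r(y)=|y|$ for $|y|\ge r$ and $\varphi_r(y)=(r^2+|y|^2)/(2r)$ for $|y|\le r$. This function is $C^{1,1}$, and
\begin{equation}\label{hess}
\na^2\varphi_r=\frac Ir\quad\text{for }|y|<r,\qquad
\na^2\varphi_r=\frac{I-\xi\otimes\xi}{|y|}\quad\text{for }|y|>r .
\end{equation}
The difference $\varphi_r-\varphi_R$ is supported in $\overline{B_R}$. If the two spheres carry no mass, mollification shows that we may use it as a test function in (\ref{peq}), and the result is (\ref{mono}). Both sides of (\ref{mono}) are continuous from the left in $r$ and $R$, so it holds for all radii.

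\begin{rem}
For smooth $u$ and $p$, differentiation of (\ref{m}) and (\ref{mono}) gives $m(r)=4\pi r^2b(r)$. Thus (\ref{mono}) is an integrated form of Lemma 1 of (\cite{constantin}). In this form it is used in (\cite{ss}).
\end{rem}

Let $P=P^+-P^-$ be any decomposition into nonnegative Radon measures. Moving the terms with $P^-$ to one side in (\ref{mono}), we obtain
\begin{equation}\label{monop}
\frac{(\mu+3P^+)(B_r)}r+\int_{r\le|y|<R}\frac{d\St+2\,dP^+}{|y|}
\le m(R)+3\int_{B_R}\frac{dP^-}{|y|}.
\end{equation}
Similarly, let $H=P+\mu/2=H^+-H^-$ with $H^\pm\ge0$. Then $\mu+3P=3H-\mu/2$ and $\St+2P=2H-\Sr$, so
\begin{equation}\label{monoh}
\frac{(\frac12\mu+3H^-)(B_r)}r+\int_{r\le|y|<R}\frac{d\Sr+2\,dH^-}{|y|}
\le -m(R)+3\int_{B_R}\frac{dH^+}{|y|}.
\end{equation}
Of course, the origin can be replaced by any other center.

\begin{lemma}\label{ldens}
Let $\overline{B_R}\subset\Omega$. If $\int_{B_R}|y|^{-1}dP^-<\infty$, then the finite limit
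\begin{equation}\label{theta}
\theta=\lim_{r\to0}\frac{\mu(B_r)}r
\end{equation}
exists, and $m(r)\to\theta$. If $\int_{B_R}|y|^{-1}dH^+<\infty$, then the limit (\ref{theta}) exists, and $m(r)\to-\theta/2$.
\end{lemma}
\pf In the first case, (\ref{monop}) shows that $\mu$ and $P^+$ have no atom at the origin, and that $|y|^{-1}$ is integrable in $B_R$ with respect to $\St+P^++P^-$. Therefore $m(r)$ has a limit, by (\ref{mono}), and $P^\pm(B_r)=o(r)$. The second case follows in the same way from (\ref{monoh}).

\medskip
The next lemma describes the energy far from the origin.

\begin{lemma}\label{ljet}
Let $\Omega=\R^3$. Assume that
\begin{equation}\label{j1}
(\mu+P^+)(B_r(x))\le Mr\quad\text{for all }x\in\R^3,\ r>0,
\end{equation}
\begin{equation}\label{j2}
\int_{|y|\ge1}\frac{d\St+dP^+}{|y|}<\infty,
\end{equation}
and
\begin{equation}\label{j3}
\kappa(x):=\int_{|y-x|\le|x|/2}\frac{dP^-(y)}{|y-x|}\longrightarrow0\quad\text{as }|x|\to\infty .
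\end{equation}
Let $|x_k|\to\infty$ and $e_k=x_k/|x_k|\to e$, and assume that the translates $\mu(x_k+\cdot)$ converge weakly to $\mu'$. Then $\mu'$ is the product of a finite measure $\sigma$ on the plane $e^\perp$ and Lebesgue measure on the line $\R e$.
\end{lemma}
\pf Fix $0<\eta<1$ and $r>0$. Let $\Lambda=I-(1-\eta)e_k\otimes e_k$, and let $E_\rho$ be the ellipsoid $\{y:\ |\Lambda(y-x_k)|<\rho\}$. We choose $R$ between $\eta|x_k|/4$ and $\eta|x_k|/2$ so that $\pa E_R$ carries no mass. Leaving out countably many values of $r$, we may assume the same about $\pa E_r$, for all $k$. For large $k$ we have
\[
B_r(x_k)\subset E_r\subset E_R\subset B_{|x_k|/2}(x_k).
\]
We test (\ref{peq}) with $\Phi(y)=(\varphi_r-\varphi_R)(\Lambda(y-x_k))$:
\[
\int\na^2\Phi:d(S+P^+I)=\int\Delta\Phi\,dP^- .
\]
In view of (\ref{hess}),
\[
\na^2\Phi\ge\Big(\frac1r{\bf 1}_{E_r}-\frac1R{\bf 1}_{E_R}\Big)\Lambda^2,
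\qquad
\Delta\Phi\le\frac{3}{\eta|y-x_k|}{\bf 1}_{E_R}.
\]
For $y\in E_R$ we have $|y\times e_k|\le R\le\eta|y|$ and $y\cdot e_k>0$, so $|\xi-e_k|\le2\eta$. Hence, for any vector $a$,
\[
|a\times e_k|^2\le|\Lambda a|^2\le2|a\times\xi|^2+9\eta^2|a|^2 .
\]
Let $S^\perp_k=\mu-(Se_k)\cdot e_k$. Then, on $E_R$,
\[
S^\perp_k+P^+\le\Lambda^2:(S+P^+I)\le2\St+3P^++9\eta^2\mu .
\]
Combining these inequalities with (\ref{j1}), we arrive at
\[
\frac{(S^\perp_k+P^+)(B_r(x_k))}r\le18\eta M+\frac{18}\eta\int_{|y|\ge|x_k|/2}\frac{d\St+dP^+}{|y|}+\frac{3\kappa(x_k)}\eta .
\]
We let $k\to\infty$ and then $\eta\to0$. It follows that the translates of $S_k^\perp$ and $P^+$ tend to zero on bounded sets. So do the translates of $P^-$, because $P^-(B_r(x_k))\le r\kappa(x_k)$. Therefore the translates of $S$ converge to $\mu'\,e\otimes e$, and (\ref{peq}) becomes
\[
(e\cdot\na)^2\mu'=0 .
\]
A mollification of $\mu'$ is nonnegative and affine on each line parallel to $e$, so it is constant on these lines. Thus $\mu'$ is a product as stated. The mass of $\sigma$ is at most $M$, by (\ref{j1}).

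\section{Weighted bounds}
Let $Q_r(x,t)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$. We say that $(u,p)$ is a suitable weak solution in $Q_1$ if
\[
u\in L^\infty(-1,0;L^2(B_1)),\qquad\na u\in L^2(Q_1),\qquad p\in L^{3/2}(Q_1),
\]
and if (\ref{ns}) and the inequality
\[
(\pa_t-\Delta)|u|^2+2|\na u|^2+\na\cdot\big((|u|^2+2p)u\big)\le2f\cdot u
\]
hold in distributions. The definition is the same in other cylinders. We assume that $f\in L^3(Q_1)$ and $\na\cdot f=0$, and we take the representative of $u$ which is weakly continuous from $[-1,0]$ to $L^2(B_1)$. A point is regular if $u$ is essentially bounded in a neighborhood of it, relative to $\{t\le0\}$, and it is singular otherwise. In sections 3--5 we fix such a solution. The letter $C$ denotes absolute constants, and $K$ denotes constants which may depend on the solution and on the bounds assumed for it.

We call $s\in(-1,0)$ \emph{admissible} if it is a Lebesgue point of the map $t\mapsto(u(t),p(t))\in L^2(B_1)\times L^1(B_1)$. Almost all times are admissible, and all are if the solution is smooth in $\overline{B_1}\times(-1,0)$. At an admissible time, $S=u\otimes u\,dy$ and $P=p\,dy$ satisfy (\ref{peq}) in $B_1$. Moreover, for all $t\in(s,0]$ and $0\le\phi\in C_0^\infty(B_1)$,
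\begin{equation}\label{lei}
\begin{aligned}
&\int|u(t)|^2\phi+2\int_s^t\!\!\int|\na u|^2\phi\\
&\quad\le\int|u(s)|^2\phi+\int_s^t\!\!\int\Big[|u|^2\Delta\phi+(|u|^2+2p)u\cdot\na\phi+2f\cdot u\,\phi\Big].
\end{aligned}
\end{equation}
Both facts follow by averaging in time and by weak continuity.

Fix $\chi\in C_0^\infty(B_{3/4})$, with $0\le\chi\le1$ and $\chi=1$ in $B_{1/2}$. With $R_i$ the Riesz transforms, we put
\[
U=\chi u,\qquad\tilde p=R_iR_j(U_iU_j),\qquad h=p-\tilde p .
\]
The function $h$ is in $L^{3/2}(Q_1)$ and is harmonic in $B_{1/2}$ for almost all $t$. Hence
\begin{equation}\label{h}
\int_{-1}^0\|h(t)\|_{L^\infty(B_{1/4})}^{3/2}\,dt<\infty .
\end{equation}
We use the weights
\[
w(y)=(1+|y|^2)^{-3/4},\qquad W(y)=\frac1r\,w\Big(\frac{y-x}r\Big).
\]
Summation over dyadic shells shows that, if a nonnegative measure $\lambda$ satisfies $\lambda(B_\rho(x))\le M_0\rho$ for all $\rho$, then
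\begin{equation}\label{shell}
\int W\,d\lambda\le C_1M_0,\qquad\int_{|y-x|\ge Rr}W\,d\lambda\le C_1M_0R^{-1/2}\quad(R\ge1),
\end{equation}
with an absolute constant $C_1$. The function $w^{3/2}$ is comparable to $(1+|y|)^{-9/4}$, which is a Muckenhoupt $A_{3/2}$ weight. Therefore, for all $x$ and $r$,
\begin{equation}\label{cz}
\int|\tilde p|^{3/2}W^{3/2}\le C\int|U|^3W^{3/2}.
\end{equation}
The following is a localized form of the weighted energy estimates of (\cite{fl}). Related bounds are in (\cite{bkt}), (\cite{kmt}).

\begin{prop}\label{pweight}
There are constants $K,r_0>0$ depending on the solution, and for each $M>0$ a number $\tau(M)\in(0,1]$ depending only on $M$, with the following property. Let $|x|\le\frac18$, $0<r\le r_0$, and $Y(t)=\int|U(t)|^2W$. If $s\in[-\tau(M)r^2,0)$ is admissible and $Y(s)\le M$, then
\begin{equation}\label{weight}
\begin{aligned}
&\sup_{s\le t\le0}Y(t)+\int_s^0\!\!\int|\na U|^2W
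+\Big(r^{-1/2}\int_s^0\!\!\int\big(|U|^3+|\tilde p|^{3/2}\big)W^{3/2}\Big)^{2/3}\\
&\qquad\le C\big(Y(s)+Kr^{1/2}\big).
\end{aligned}
\end{equation}
\end{prop}
\pf Let $D=\int|\na U|^2W$ and $Z=\int|U|^3W^{3/2}$. We take $\phi=\chi^2W$ in (\ref{lei}). For $|y|\ge\frac14$, the function $W$ and its first two derivatives are bounded by $Cr^{1/2}$, so the terms coming from this region are at most $Kr^{1/2}$. In $B_{1/4}$ we have $\phi=W$ and $u=U$. There we write $p=\tilde p+h$, and we use (\ref{cz}) together with
\[
W\le\frac1r,\quad|\Delta W|\le\frac{C}{r^2}W,\quad|\na W|\le Cr^{-1/2}W^{3/2},\quad\int\frac{|\na W|^2}W\le C.
\]
We obtain
\[
Y(t)+\int_s^tD\le Y(s)+Kr^{1/2}+\int_s^t\big[Cr^{-2}Y+Cr^{-1/2}Z+kY^{1/2}\big],
\]
where $k=C\|h\|_{L^\infty(B_{1/4})}+2r^{-1/2}\|f\|_{L^2(B_1)}$. Because $|s|\le r^2$, it follows from (\ref{h}) and $f\in L^3$ that $\int_s^0k\le K(r^{2/3}+r^{5/6})$. The Gagliardo-Nirenberg inequality for $UW^{1/2}$ gives
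\begin{equation}\label{gn}
Z\le CY^{3/4}(D+r^{-2}Y)^{3/4}.
\end{equation}
By Young's inequality, $Y(t)+\frac12\int_s^tD\le\Psi(t)$, where
\[
\Psi(t)=Y(s)+K_0r^{1/2}+\int_s^t\big[C_0r^{-2}(Y+Y^3)+k(1+Y)\big].
\]
Here $C_0$ is absolute, and $K_0>0$ is chosen so that also $\int_s^0k\le K_0r^{1/2}$. We take $r_0<1$ and $\tau=\tau(M)\le1$ with
\[
K_0r_0^{1/2}\le\tfrac18,\qquad8C_0\tau\big(1+4(M+1)^2\big)\le1 .
\]
Let $\beta=Y(s)+2K_0r^{1/2}\le M+1$. As long as $\Psi\le2\beta$, the definition of $\Psi$ gives $\Psi\le\beta+\beta/4+\beta/4$. Since $\Psi$ is continuous, $\Psi\le2\beta$ on $[s,0]$. This bounds the first two terms of (\ref{weight}). By (\ref{gn}) and H\"older's inequality in time, $r^{-1/2}\int_s^0Z\le C\beta^{3/2}$. Together with (\ref{cz}), this bounds the third.

\section{Rescaled limits}
In this section we assume that there are admissible times $t_n\uparrow0$ such that
\begin{equation}\label{morrey}
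\int_{B_\rho}|U(y,t_n)|^2dy\le M_0\rho\qquad\text{for all }\rho>0\text{ and all }n .
\end{equation}
We put $\tau=\tau(C_1M_0)$ and $r_n=\sqrt{-t_n/\tau}$, and we define, for $-\tau\le t\le0$,
\[
v_n(y,t)=r_nU(r_ny,r_n^2t),\qquad q_n(y,t)=r_n^2\,\tilde p(r_ny,r_n^2t).
\]
The time $t_n$ corresponds to $t=-\tau$. For all $R\ge1$ we have
\begin{equation}\label{growth}
\begin{gathered}
\sup_{-\tau\le t\le0}\int_{B_R}|v_n|^2+\int_{-\tau}^0\!\int_{B_R}|\na v_n|^2\le KR,\\
\int_{-\tau}^0\!\int_{B_R}\big(|v_n|^3+|q_n|^{3/2}\big)\le KR^2 .
\end{gathered}
\end{equation}
If $Rr_n\le r_0$, this follows from (\ref{shell}) and Proposition \ref{pweight}, with $x=0$, $r=Rr_n$ and $s=t_n$. For larger $R$ it follows by scaling from the fact that $U$ has finite energy and dissipation.

In the ball $|y|<1/(4r_n)$, $v_n$ is a suitable weak solution with pressure $q_n+h_n$ and force $f_n$, where $h_n=r_n^2h(r_ny,r_n^2t)$ and $f_n=r_n^3f(r_ny,r_n^2t)$. For $R\le1/(4r_n)$ we have, using (\ref{h}),
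\begin{equation}\label{hf}
\int_{-\tau}^0\!\int_{B_R}|h_n|^{3/2}\le KR^3r_n,\qquad\int_{-\tau}^0\!\int_{B_R}|f_n|^3\le Kr_n^4 .
\end{equation}
By (A4) of the Appendix we may pass to a subsequence so that, in each $B_R\times(-\tau,0)$, $v_n\to v$ strongly in $L^3$ and $q_n\to q$ weakly in $L^{3/2}$, and so that $v_n(t)\to v(t)$ weakly in $L^2(B_R)$ for every $t\in[-\tau,0]$. The limit $(v,q)$ is a suitable weak solution without force, and it satisfies (\ref{growth}).

\begin{lemma}\label{lzero}
If $v=0$, then $(0,0)$ is a regular point of $u$.
\end{lemma}
\pf By (\ref{growth}) and (\ref{hf}), Lemma \ref{leps} of the Appendix applies to $v_n$ in $Q_{\sqrt\tau}$ when $n$ is large.

\begin{lemma}\label{lfinal}
Let $t_n\uparrow0$ be admissible times with
\[
\sup_n\int_{B_1}\Big(|p(y,t_n)|+\frac{p_-(y,t_n)}{|y|}\Big)dy<\infty .
\]
Then (\ref{morrey}) holds for some $M_0$. For any such $M_0$, the limit satisfies $v(\cdot,0)=0$.
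\end{lemma}
\pf The inequality (\ref{monop}) at time $t_n$, with $R=\frac34$, gives (\ref{morrey}) and
\begin{equation}\label{tan}
\int_{B_{3/4}}\frac{|\xi\times u(y,t_n)|^2+p_+(y,t_n)}{|y|}\,dy\le K .
\end{equation}
By weak continuity of $u$, the function $|\xi\times u(y,0)|^2/|y|$ is integrable in $B_{3/4}$. Hence, for each $R$,
\[
\int_{B_R}\frac{|\xi\times v_n(y,0)|^2}{|y|}\,dy=\int_{B_{Rr_n}}\frac{|\xi\times u(y,0)|^2}{|y|}\,dy\longrightarrow0 .
\]
So $v(y,0)=a(y)\xi$, with a scalar $a\in L^2_{loc}(\R^3)$. This field is divergence-free. Testing with products of a function of $|y|$ and a function of $\xi$, we see that $|y|^2a(y)$ depends only on $\xi$. Such a function $a$ is square integrable near the origin only if it vanishes.

\medskip
Weak convergence at the final time may lose energy. The next lemma keeps track of it.

\begin{lemma}\label{len}
Assume that $|u(y,t_n)|^2dy$ converges weakly in $B_1$ to a measure $\mu$ for which the limit $\theta$ in (\ref{theta}) exists. Let $\phi=\phi(|y|)\ge0$ be in $C_0^\infty(\R^3)$. Then, for $s=-\tau$ and for almost all $s\in(-\tau,0)$,
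\begin{equation}\label{en}
\begin{aligned}
&\theta\int_0^\infty\phi(\rho)\,d\rho+2\int_s^0\!\!\int|\na v|^2\phi\\
&\quad\le\liminf_{n\to\infty}\int|v_n(s)|^2\phi+\int_s^0\!\!\int\Big[|v|^2\Delta\phi+(|v|^2+2q)v\cdot\na\phi\Big].
\end{aligned}
\end{equation}
For almost all $s$, the lower limit is at most $\int|v(s)|^2\phi$.
\end{lemma}
\pf Let $s$ be such that all the times $r_n^2s$ are admissible. We apply (\ref{lei}) between $r_n^2s$ and $t_j$, with the test function $r_n^{-1}\phi(y/r_n)$, and we let $j\to\infty$ with $n$ fixed. The first term becomes
\[
\frac1{r_n}\int\phi\Big(\frac y{r_n}\Big)d\mu=-\int_0^\infty\phi'(\rho)\frac{\mu(B_{r_n\rho})}{r_n}\,d\rho .
\]
As $n\to\infty$ this tends to $\theta\int_0^\infty\phi\,d\rho$. In the other terms we rescale and pass to the limit, using (\ref{hf}), the convergence of $v_n$ and $q_n$, and lower semicontinuity of the dissipation. The last assertion holds because a subsequence of $v_n(s)$ converges strongly in $L^2_{loc}$ for almost all $s$.

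\medskip
For a pair $(v,q)$ defined in $\R^3\times(-\tau,0)$ we put $w_x(y)=w(y-x)$ and
\[
N(x)=\sup_t\int|v|^2w_x+\int_{-\tau}^0\!\int|\na v|^2w_x
+\Big(\int_{-\tau}^0\!\int\big(|v|^3+|q|^{3/2}\big)w_x^{3/2}\Big)^{2/3}.
\]
We use the argument of (\cite{ess}) in the following form, in which decay is needed in one half-space only.

\begin{prop}\label{pbu}
Let $(v,q)$ be a suitable weak solution without force in $B_R\times(-\tau,0)$ for every $R$. Assume that $N$ is bounded and that $v(\cdot,0)=0$. Assume that, for some unit vector $\nu$,
\begin{equation}\label{half}
\lim_{L\to\infty}\ \sup_{x\cdot\nu\ge L}\ \int_{-\tau}^0\!\int_{B_1(x)}|v|^3=0 .
\end{equation}
Then $v=0$.
\end{prop}
\pf Let $0<\tau_1<\tau_2<\tau\le1$ and $a=\sqrt{\tau-\tau_2}$. We apply Lemma \ref{leps} in the cylinders $Q_a(x,t)$, with $-\tau_2\le t\le0$ and $x\cdot\nu\ge L$. If $L$ is large, it shows that $v$ is bounded in $\{x\cdot\nu>L\}\times(-\tau_2,0)$. By (A2), all space derivatives of $v$ are bounded in $\mathcal O=\{x\cdot\nu>L+1\}\times(-\tau_1,0)$. By the vorticity equation, $\omega=\na\times v$ is Lipschitz continuous in $\mathcal O$ and satisfies
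\begin{equation}\label{vort}
|\pa_t\omega-\Delta\omega|\le K(|\omega|+|\na\omega|)
\end{equation}
there. It vanishes at $t=0$. By (A5), $\omega=0$ in $\mathcal O$.

By (A3), for almost all $t\in(-\tau_1,0)$ there is no singular point at time $t$. Fix such a time, a point $x_1$ with $x_1\cdot\nu>L+1$, and any $R>0$. Then $v$ is bounded in a neighborhood of $\overline{B_R(x_1)}\times\{t\}$. By (A2), an inequality of the form (\ref{vort}) holds in a smaller neighborhood. As $\omega$ vanishes near $(x_1,t)$, it follows from (A6) that $\omega(\cdot,t)=0$ in $B_R(x_1)$. Thus $v(\cdot,t)$ is harmonic in $\R^3$. Since $\int|v(t)|^2w<\infty$, the mean value property gives $v(\cdot,t)=0$. Finally, $\tau_1<\tau$ was arbitrary.

\section{Regularity criteria}
In the three theorems of this section, $(u,p)$ is a suitable weak solution in $Q_1$, and $t_n\uparrow0$ is any sequence of admissible times such that
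\begin{equation}\label{norm}
\sup_n\int_{B_1}|p(y,t_n)|\,dy<\infty .
\end{equation}
A normalization is necessary, because a function of time can be added to $p$. If $p$ has mean zero in $B_1$, then (\ref{norm}) follows from the other hypothesis of Theorem \ref{tmain} or Theorem \ref{tpoint}.

We use the Lorentz norm
\[
\|g\|_{L^{3/2,1}}=\int_0^\infty\big|\{|g|>\lambda\}\big|^{2/3}d\lambda .
\]
Its unit ball is bounded, convex and closed in $L^{3/2}$, hence weakly compact there. Since $\int_E|y-x|^{-1}dy\le C|E|^{2/3}$ for any measurable set $E$, we have
\begin{equation}\label{lor}
\int\frac{|g(y)|}{|y-x|}\,dy\le C\|g\|_{L^{3/2,1}} .
\end{equation}
We recall also Newton's formula for a rotation invariant measure $G\ge0$:
\begin{equation}\label{newton}
\int\frac{dG(y)}{|y-x|}=\int\frac{dG(y)}{\max(|x|,|y|)}\le\int\frac{dG(y)}{|y|}.
\end{equation}

\begin{thm}\label{tmain}
Assume (\ref{norm}), and assume that $p(\cdot,t_n)\ge-g_n$ in $B_1$, where the functions $g_n\ge0$ satisfy one of the following conditions:
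\begin{enumerate}
\item[(a)] $\sup_n\|g_n\|_{L^{3/2,1}(B_1)}<\infty$;
\item[(b)] the $g_n$ are radial, and $\sup_n\int_{B_1}g_n(y)|y|^{-1}dy<\infty$.
\end{enumerate}
Then $(0,0)$ is a regular point.
\end{thm}
\pf We extend $g_n$ by zero. By (\ref{lor}) or (\ref{newton}), the potentials $\int g_n(y)|y-x|^{-1}dy$ are bounded uniformly in $x$ and $n$. We apply (\ref{monop}) at time $t_n$, with center $x\in B_{3/4}$ and $R=\frac18$, and obtain
\begin{equation}\label{allx}
\int_{B_\rho(x)}\big(|u|^2+p_+\big)(y,t_n)\,dy\le K\rho\qquad\text{for }0<\rho<\tfrac18 .
\end{equation}
As $U$ is supported in $B_{3/4}$ and has bounded energy, there is $M_0$ such that $\int_{B_\rho(x)}|U(t_n)|^2\le M_0\rho$ for all $x\in\R^3$ and all $\rho>0$. We construct $(v,q)$ as in section 4, with this $M_0$. By Lemma \ref{lfinal}, $v(\cdot,0)=0$.

We look first at the initial time of the rescaled solutions. Along a subsequence we have weak limits of measures in $\R^3$,
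\begin{gather*}
(v_n\otimes v_n)(y,-\tau)\,dy\to S,\\
r_n^2\,p_\pm(r_ny,t_n)\,dy\to P^\pm,\qquad r_n^2\,g_n(r_ny)\,dy\to G .
\end{gather*}
The pair $S$, $P=P^+-P^-$ solves (\ref{peq}) in $\R^3$, and $P^-\le G$. The bounds (\ref{allx}) and (\ref{tan}) are scale invariant, and they give (\ref{j1}) and (\ref{j2}). The conditions (a) and (b) are scale invariant as well. In case (a), $G$ has a density in $L^{3/2,1}(\R^3)$, and (\ref{lor}) gives
\[
\kappa(x)\le C\big\|G\,{\bf 1}_{\{|y|\ge|x|/2\}}\big\|_{L^{3/2,1}} .
\]
In case (b), $G$ is rotation invariant, $\int|y|^{-1}dG<\infty$, and (\ref{newton}) gives
\[
\kappa(x)\le\int_{|y|\ge|x|/2}\frac{dG}{|y|}.
\]
In both cases (\ref{j3}) follows by dominated convergence. So Lemma \ref{ljet} applies to $\mu={\rm tr}\,S$.

Next, we fix $x\in\R^3$ and use Proposition \ref{pweight} with center $r_nx$, radius $r_n$ and $s=t_n$. By the tail bound in (\ref{shell}), $\int|v_n(-\tau)|^2w_x\to\int w_x\,d\mu$. Thus, by lower semicontinuity,
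\begin{equation}\label{Nmu}
N(x)\le C\int w_x\,d\mu\le CM_0\qquad\text{for all }x\in\R^3 .
\end{equation}

We claim that
\begin{equation}\label{decay}
\lim_{|x|\to\infty}\int_{-\tau}^0\!\int_{B_1(x)}|v|^3=0 .
\end{equation}
Let $|x_k|\to\infty$. We pass to a subsequence such that $x_k/|x_k|\to e$ and $\mu(x_k+\cdot)\to\mu'$. By (\ref{Nmu}), we may assume also that the translates $(v,q)(x_k+\cdot,\cdot)$ converge, in the sense of (A4), to a suitable weak solution $(v',q')$. Then $v'(\cdot,0)=0$. Using again the tail bound in (\ref{shell}), we see that (\ref{Nmu}) holds for $\mu'$ and for the function $N'$ associated with $(v',q')$. By Lemma \ref{ljet}, integrating first in the direction $e$,
\[
N'(x)\le C\int w_x\,d\mu'\le C\int_{e^\perp}\big(1+|z-x^\perp|^2\big)^{-1/4}d\sigma(z),
\]
where $x^\perp$ is the projection of $x$ on $e^\perp$. The measure $\sigma$ is finite, so the right side tends to zero as $|x^\perp|\to\infty$. Hence $v'$ satisfies (\ref{half}) for any unit vector $\nu$ perpendicular to $e$, and Proposition \ref{pbu} gives $v'=0$. The translates converge strongly in $L^3(B_1\times(-\tau,0))$, and the sequence $x_k$ was arbitrary. This proves (\ref{decay}).

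Now Proposition \ref{pbu} applies to $v$ itself. So $v=0$, and the theorem follows from Lemma \ref{lzero}.

\medskip
In the second criterion the potential is controlled only at the origin.

\begin{thm}\label{tpoint}
There is an absolute constant $\epsilon_0>0$ such that, if (\ref{norm}) holds and
\[
\int_{B_1}\frac{p_-(y,t_n)}{|y|}\,dy\le\epsilon_0\qquad\text{for all }n,
\]
then $(0,0)$ is a regular point.
\end{thm}
\begin{rem}
The constant $\epsilon_0$ does not depend on the energy of $u$, on $f$, or on the bound in (\ref{norm}).
\end{rem}
\pf By Lemma \ref{lfinal} we have a limit $(v,q)$ with $v(\cdot,0)=0$. This time we take limits of measures without rescaling. Along a subsequence, in $B_1$,
\[
(u\otimes u)(y,t_n)\,dy\to S,\qquad p_\pm(y,t_n)\,dy\to P^\pm .
\]
Then (\ref{peq}) holds and $\int_{B_1}|y|^{-1}dP^-\le\epsilon_0$. By Lemma \ref{ldens}, the density $\theta$ of $\mu={\rm tr}\,S$ exists, and $m(r)\to\theta$.

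We show that $\theta=0$. By (A3), the singular points of $v$ at $t=0$ form a set of zero length, so some sphere centered at the origin contains none of them. By (A2), $v$ and $\na v$ are bounded in a shell around this sphere, for $t$ near $0$. As $t\uparrow0$, $v(t)$ tends to zero weakly, and therefore uniformly, in the shell. In (\ref{en}) we take a nonzero $\phi$ supported in the shell, and we let $s\uparrow0$ outside a null set. The right side tends to zero, so $\theta=0$.

We can now choose $R<\frac12$ such that $m(R)<\epsilon_0$ and $\pa B_R$ carries no mass of $\mu$ or $P^\pm$. For large $n$ we have $R^{-1}\int_{B_R}(|u|^2+3p)(y,t_n)\,dy<\epsilon_0$. The inequality (\ref{monop}) at time $t_n$ gives
\[
\int_{B_\rho}|u(y,t_n)|^2dy\le4\epsilon_0\rho\qquad\text{for all }\rho<R .
\]
Let $a=\sqrt{-t_n}$, $r=a/\sqrt{\tau(1)}$ and $x=0$. By (\ref{shell}), applied to the restriction of $|u(t_n)|^2dy$ to $B_R$,
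\[
Y(t_n)\le4C_1\epsilon_0+KR^{-3/2}r^{1/2}\le5C_1\epsilon_0
\]
for large $n$. We require $5C_1\epsilon_0\le1$ and apply Proposition \ref{pweight} with $M=1$. Since $\tau(1)$ is an absolute constant, we obtain
\[
a^{-2}\int_{Q_a}\big(|u|^3+|\tilde p|^{3/2}\big)\le C\epsilon_0^{3/2}
\]
for large $n$. By (\ref{h}), $a^{-2}\int_{Q_a}|h|^{3/2}+a^4\int_{Q_a}|f|^3\to0$. If $\epsilon_0$ is small enough, (A1) applies in $Q_a$, and the origin is regular.

\medskip
For the head pressure, the limit at the final time is tangent to spheres, and the argument of Lemma \ref{lfinal} does not show that it vanishes. We prove instead that the limit has no dissipation.

\begin{thm}\label{thead}
Assume (\ref{norm}) and
\begin{equation}\label{headc}
\lim_{R\to0}\ \limsup_{n\to\infty}\int_{B_R}\Big(p+\frac{|u|^2}2\Big)_+(y,t_n)\,\frac{dy}{|y|}=0 .
\end{equation}
Then $(0,0)$ is a regular point.
\end{thm}
\pf Let $\alpha(R)$ be the upper limit in (\ref{headc}). By (\ref{norm}), $\alpha(1)$ is finite. After we discard finitely many $n$, (\ref{monoh}) gives (\ref{morrey}), and we have a limit $(v,q)$. Along a subsequence, $(u\otimes u)(t_n)\,dy\to S$ and $(p+|u|^2/2)_\pm(t_n)\,dy\to H^\pm$ in $B_1$. The second part of Lemma \ref{ldens} applies, so the density $\theta$ of $\mu={\rm tr}\,S$ exists and $m(R)\to-\theta/2$.

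Fix $\rho>0$, and let $\pa B_R$ carry no mass of $\mu$ or $H^\pm$. We use (\ref{monoh}) at time $t_n$ with $r=r_n\rho$:
\[
\limsup_{n\to\infty}\frac1\rho\int_{B_\rho}|v_n(-\tau)|^2\le-2m(R)+6\alpha(R).
\]
The right side tends to $\theta$ as $R\to0$. If $\phi$ is radial and nonincreasing, we integrate against $-\rho\,\phi'(\rho)\,d\rho$. In view of the uniform bound (\ref{morrey}), this gives
\[
\limsup_{n\to\infty}\int|v_n(-\tau)|^2\phi\le\theta\int_0^\infty\phi(\rho)\,d\rho .
\]
Hence the initial and final energies can be dropped from (\ref{en}) at $s=-\tau$. Let $\mathcal D(R)=\int_{-\tau}^0\int_{B_R}|\na v|^2$. For $R\ge1$, taking $\phi=1$ in $B_R$ and $\phi=0$ outside $B_{2R}$, and using (\ref{growth}), we obtain
\begin{equation}\label{DR}
\mathcal D(R)\le\frac KR+\frac CR\int_{-\tau}^0\!\int_{B_{2R}}\big(|v|^3+|q|^{3/2}\big).
\end{equation}
The weight $w^{3/2}$ decays like $|y|^{-9/4}$, and the integrals of $|v_n|^3$ in (\ref{growth}) grow at most quadratically. So we can pass to the limit in (\ref{cz}):
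\begin{equation}\label{czlim}
\int_{-\tau}^0\!\int_{B_R}|q|^{3/2}\le C\int_{-\tau}^0\!\int|v|^3\,w(y/R)^{3/2}.
\end{equation}
Suppose that $\mathcal D(R)\le KR^\gamma$ for all $R\ge1$, with $0\le\gamma\le1$. The Gagliardo-Nirenberg inequality in $B_R$ and (\ref{growth}) give
\[
\int_{-\tau}^0\!\int_{B_R}|v|^3\le KR^{3/4}\big(\mathcal D(R)+R^{-1}\big)^{3/4}\le KR^{3(1+\gamma)/4}.
\]
Summing over dyadic shells in (\ref{czlim}), we get the same bound for $|q|^{3/2}$. Then (\ref{DR}) gives $\mathcal D(R)\le KR^{(3\gamma-1)/4}$. We start from $\gamma=1$, which holds by (\ref{growth}), and obtain successively the exponents $\frac12$, $\frac18$ and $-\frac5{32}$. Because $\mathcal D$ is nondecreasing, it vanishes. So $v$ is constant in space, and $v=0$ by (\ref{growth}). Lemma \ref{lzero} completes the proof.

\section{Applications}
We return to the whole space. Let $u$ be a smooth solution of (\ref{ns}) in $\R^3\times[0,T)$, bounded on $\R^3\times[0,T']$ for each $T'<T$, with $u\in L^\infty(0,T;L^2)$ and $\na u\in L^2(0,T;L^2)$. The force may be any smooth compactly supported field. We replace it by its divergence-free part, so that
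\[
p=R_iR_j(u_iu_j).
\]
This changes the pressure by a bounded function, which has no effect on the statement below.

\begin{thm}\label{tcauchy}
If $u$ is unbounded, then there is a singular point $(x_0,T)$. At every singular point $(x_0,T)$, and for every $\rho>0$, the relations (\ref{main}), (\ref{point}) and (\ref{minmax}) hold. Moreover,
\begin{equation}\label{sphere}
\lim_{t\uparrow T}\int_0^\rho r\,\max_{|y-x_0|=r}p_-(y,t)\,dr=\infty,
\end{equation}
and the norms of $p_-$ and of $(p+|u|^2/2)_+$ in $L^\gamma(B_\rho(x_0))$ tend to infinity as $t\uparrow T$, for each $\frac32<\gamma\le\infty$.
\end{thm}
\pf The function $|u|^3+|p|^{3/2}+|f|^3$ is integrable in $\R^3\times(0,T)$. By (A1), $u$ is bounded for large $|x|$ and $t$ near $T$. So, if $u$ is unbounded, a singular point exists by compactness.

Suppose that one of the assertions fails at a singular point $(x_0,T)$, along a sequence $t_n\uparrow T$. Then either $p_-(t_n)$ or $p_+(t_n)$ is bounded in $L^1(B_\rho(x_0))$. Let $0\le\zeta\in C_0^\infty(B_\rho(x_0))$, with $\zeta=1$ in $B_{\rho/2}(x_0)$. We have
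\[
\Big|\int p\,\zeta\Big|=\Big|\int u_iu_j\,R_iR_j\zeta\Big|\le C(\zeta)\|u\|_{L^2}^2 .
\]
Therefore $p(t_n)$ is bounded in $L^1(B_{\rho/2}(x_0))$. We rescale a small cylinder $Q_a(x_0,T)$ to $Q_1$, and then (\ref{norm}) holds.

The failure of (\ref{main}) contradicts Theorem \ref{tmain}(a), the failure of (\ref{sphere}) contradicts Theorem \ref{tmain}(b), and the failure of (\ref{point}) contradicts Theorem \ref{tpoint}. A bound for $p_-(t_n)$ in $L^\gamma$, with $\gamma>\frac32$, implies a bound in $L^{3/2,1}$ on a ball. A bound for $(p+|u|^2/2)_+(t_n)$ in $L^\gamma$ implies (\ref{headc}) by H\"older's inequality, and contradicts Theorem \ref{thead}. The case $\gamma=\infty$ is (\ref{minmax}).

\begin{rem}
The criteria of (\cite{ss}) are contained in Theorems \ref{tpoint} and \ref{thead}. Indeed, under their continuity assumption the potential of $g(\cdot,t)$ over $B_R(x_0)$ converges, as $t\uparrow T$, to the finite potential of $g(\cdot,T)$, and the latter tends to zero with $R$.
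\end{rem}

\begin{rem}
Theorem \ref{tmain} is local. It gives (\ref{main}) and (\ref{sphere}) also at an interior singular point of a suitable weak solution in any domain, with $p$ replaced by its deviation from its mean over $B_\rho(x_0)$, and with the limit taken over admissible times.
\end{rem}

\section{Appendix}
We list the known results used above. In (A1)--(A4), solutions are suitable weak solutions with divergence-free force, and the statements are applied after translation and scaling.

\medskip
\noindent(A1) (\cite{ckn}, Proposition 1.) There is an absolute $\epsilon_1>0$ such that $\int_{Q_1}(|u|^3+|p|^{3/2}+|f|^3)\le\epsilon_1$ implies $|u|\le C$ in $Q_{1/2}$.

\medskip
\noindent(A2) (\cite{serrin}.) If $f=0$, $|u|\le A$ in $Q_1$ and $\int_{Q_1}|\na u|^2\le A$, then each space derivative of $u$ is bounded in $Q_{1/2}$, by a constant depending only on $A$ and on its order.

\medskip
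\noindent(A3) (\cite{ckn}; see \cite{ls} for the version with backward cylinders.) If $f=0$, the set of singular points, including those at the final time, has zero one-dimensional parabolic Hausdorff measure.

\medskip
\noindent(A4) (Aubin-Lions compactness; see \cite{lin}.) Consider solutions in a cylinder $B\times(-\tau,0)$, with velocities bounded in $L^\infty(dt;L^2)\cap L^2(dt;H^1)$, pressures bounded in $L^{3/2}$, and forces tending to zero in $L^3$. Along a subsequence, the velocities converge strongly in $L^3$, and weakly in $L^2(B)$ at every $t\in[-\tau,0]$, and the pressures converge weakly in $L^{3/2}$. The limit is a suitable weak solution without force.

\medskip
In the next two statements, $\omega$ is a vector field which satisfies (\ref{vort}), and $\omega$, $\na\omega$, $\na^2\omega$, $\pa_t\omega$ are bounded in the indicated region.

\medskip
\noindent(A5) (\cite{ess}, Theorem 5.1.) If the region is a half-space times $(-\tau,0)$, and $\omega(\cdot,0)=0$, then $\omega=0$ in the region.

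\medskip
\noindent(A6) (\cite{ess}, Theorem 4.1.) If the region is $B_R(x_1)\times(t-\delta,t)$, and $\omega$ vanishes near $(x_1,t)$, then $\omega(\cdot,t)=0$ in $B_R(x_1)$.

\medskip
Finally, we recall the standard way to remove the smallness of the pressure from (A1).

\begin{lemma}\label{leps}
For each $A>0$ there are $\delta,\vartheta\in(0,\frac12)$ such that, if $(u,p)$ is a suitable weak solution in $Q_1$ with
\[
\int_{Q_1}|p|^{3/2}\le A,\qquad\int_{Q_1}\big(|u|^3+|f|^3\big)\le\delta,
\]
then $|u|\le C/\vartheta$ in $Q_{\vartheta/2}$.
\end{lemma}
\pf The pressure is the sum of $R_iR_j({\bf 1}_{B_1}u_iu_j)$ and a function harmonic in $B_1$. The boundedness of the Riesz transforms and the mean value property give, for $\vartheta<\frac12$,
\[
\vartheta^{-2}\int_{Q_\vartheta}\big(|u|^3+|p|^{3/2}\big)+\vartheta^4\int_{Q_\vartheta}|f|^3\le C\vartheta^{-2}\delta+C\vartheta(A+\delta).
\]
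We choose $\vartheta$, and then $\delta$, so that the right side is at most $\epsilon_1$, and we apply (A1) in $Q_\vartheta$.

\begin{thebibliography}{99}
\bibitem{abbesov} D. Albritton, T. Barker, Global weak Besov solutions of the Navier-Stokes equations and applications, Arch. Ration. Mech. Anal. {\bf 232} (2019), 197--263.
\bibitem{ablocal} D. Albritton, T. Barker, Localised necessary conditions for singularity formation in the Navier-Stokes equations with curved boundary, arXiv:1811.00507.
\bibitem{bw} T. Barker, W. Wang, Estimates of the singular set for the Navier-Stokes equations with supercritical assumptions on the pressure, arXiv:2111.15444.
\bibitem{bg} L. C. Berselli, G. P. Galdi, Regularity criteria involving the pressure for the weak solutions to the Navier-Stokes equations, Proc. Amer. Math. Soc. {\bf 130} (2002), 3585--3595.
\bibitem{bkt} Z. Bradshaw, I. Kukavica, T.-P. Tsai, Existence of global weak solutions to the Navier-Stokes equations in weighted spaces, arXiv:1910.06929.
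\bibitem{ckn} L. Caffarelli, R. Kohn, L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. {\bf 35} (1982), 771--831.
\bibitem{constantin} P. Constantin, Local formulas for the hydrodynamic pressure and applications, arXiv:1309.5789.
\bibitem{ess} L. Escauriaza, G. Seregin, V. \v Sver\'ak, $L_{3,\infty}$-solutions of Navier-Stokes equations and backward uniqueness, Russian Math. Surveys {\bf 58} (2003), 211--250.
\bibitem{fl} P. G. Fern\'andez-Dalgo, P. G. Lemari\'e-Rieusset, Weak solutions for Navier-Stokes equations with initial data in weighted $L^2$ spaces, Arch. Ration. Mech. Anal. {\bf 237} (2020), 347--382.
\bibitem{kmt} K. Kang, H. Miura, T.-P. Tsai, An $\epsilon$-regularity criterion and estimates of the regular set for Navier-Stokes flows in terms of initial data, arXiv:2006.13145.
\bibitem{ls} O. A. Ladyzhenskaya, G. A. Seregin, On partial regularity of suitable weak solutions to the three-dimensional Navier-Stokes equations, J. Math. Fluid Mech. {\bf 1} (1999), 356--387.
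\bibitem{leiren} Z. Lei, X. Ren, A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing, arXiv:2611.41379.
\bibitem{lin} F. Lin, A new proof of the Caffarelli-Kohn-Nirenberg theorem, Comm. Pure Appl. Math. {\bf 51} (1998), 241--257.
\bibitem{seregin} G. Seregin, A certain necessary condition of potential blow up for Navier-Stokes equations, Comm. Math. Phys. {\bf 312} (2012), 833--845.
\bibitem{ss} G. Seregin, V. \v Sver\'ak, Navier-Stokes equations with lower bounds on the pressure, Arch. Ration. Mech. Anal. {\bf 163} (2002), 65--86.
\bibitem{serrin} J. Serrin, On the interior regularity of weak solutions of the Navier-Stokes equations, Arch. Ration. Mech. Anal. {\bf 9} (1962), 187--195.
\end{thebibliography}

\end{document}
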